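# Weighted linear delta-matroid parity in strongly polynomial time and in matrix multiplication time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Koana and Wahlström gave a randomized pseudopolynomial algorithm for weighted linear delta-matroid parity and intersection. We give a deterministic strongly polynomial algorithm. For integer weights bounded by $W$, we also reduce the randomized cost of finding a solution from $\tilde O(Wn^{\omega+1})$ to $\tilde O(Wn^\omega)$. The same bound holds for shortest disjoint $\mathcal S$-paths and for exact-weight perfect matching. This answers both numbered open questions of their paper.

## 1. Introduction

A matrix is *alternating* if it is skew-symmetric with zero diagonal. A *projected linear delta-matroid* on $V$ is given by an alternating $n\times n$ matrix $A$ over a field $\mathbb F$, indexed by a disjoint union $V\cup V_c\cup V_p$. A set $F\subseteq V$ is *feasible* if $A[F\cup V_c\cup S]$ is nonsingular for some $S\subseteq V_p$. The delta-matroid is *linear* if $V_p=\emptyset$. The usual twist representation can be put in this form by at most doubling the order [KW].

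In *weighted parity*, $V$ is partitioned into weighted pairs, and we seek a feasible union of pairs of maximum weight. In *weighted intersection*, we seek a maximum-weight set that is feasible in two given delta-matroids. Weights may have either sign.

Throughout, $\omega$ is the matrix multiplication exponent, and $\tilde O$ hides polylogarithmic factors.

### Previous results

- Geelen, Iwata and Murota [GIM] solved unweighted linear delta-matroid parity deterministically. Kakimura and Takamatsu [KT] solved special cases of the maximum-cardinality problem.
- For integer weights bounded by $W$, Koana and Wahlström [KW] compute the optimum value in $\tilde O(Wn^\omega)$ field operations and a solution in $\tilde O(Wn^{\omega+1})$. Both algorithms are randomized. They ask for (1) a strongly polynomial algorithm, and (2) an $\tilde O(Wn^\omega)$ algorithm for shortest disjoint $\mathcal S$-paths.
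- For the special case of weighted linear *matroid* parity, Iwata and Kobayashi [IK] gave a deterministic strongly polynomial algorithm. They also report independent work of Pap. For $m$ pairs and rank $r$, Cheung, Lau and Leung [CLL] gave a randomized $\tilde O(Wmr^\omega)$ algorithm. Yamaguchi [Y] reduced shortest disjoint $\mathcal S$-paths to this problem.
- Cygan, Gabow and Sankowski [CGS] find a minimum-weight perfect matching in randomized time $\tilde O(Wn^\omega)$.
- Sato and Yamaguchi [SY] decide exact matching with 0/1 weights in $O(n^\omega)$ operations. Within the same bound they compute the minimum length of an $\mathcal S$-path packing that covers all terminals, for unit lengths. Constructing a solution costs them $O(n^{\omega+1})$ in the worst case, and they ask for a faster construction.

### New results

**Theorem 1.** Weighted parity and weighted intersection for projected linear delta-matroids over a finite field, with arbitrary rational weights, can be solved deterministically in strongly polynomial time. The algorithm uses $n^{O(1)}$ arithmetic operations on field elements and weights. Over $\mathbb Q$, the number of operations is polynomial in the encoding length of the matrices and independent of the weights.

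To our knowledge, no polynomial algorithm was known for weights in binary, even with randomization, and no deterministic one was known for unit weights. The exponent in Theorem 1 is large, and we do not improve the running time of [IK] on matroids.

For the next theorem, let $\mathcal S$ be a partition of a set of terminals in a graph. An *$\mathcal S$-path* joins terminals in different classes and has no internal terminal.

**Theorem 2.** Let the weights be integers of absolute value at most $W\ge1$, and let matrices be over a finite field. With high probability, one can find each of the following objects, or report that none exists, in the stated number of field operations.

- **(a)** A solution of maximum weight, or of any prescribed weight, to projected linear delta-matroid parity or intersection: $\tilde O(Wn^\omega)$.
- **(b)** Given $m$ pairs of vectors spanning $\mathbb F^r$, a basis consisting of pairs and having minimum or prescribed weight: $\tilde O(Wmr^{\omega-1})$.
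- **(c)** A perfect matching of prescribed weight in a simple $n$-vertex graph: $\tilde O(Wn^\omega)$.
- **(d)** Given $k$ and a simple $n$-vertex graph with nonnegative edge lengths, $k$ vertex-disjoint $\mathcal S$-paths of minimum total length: $\tilde O(Wn^\omega)$.

Theorem 1 answers question (1) of [KW], and Theorem 2(d) answers question (2).

### Methods and credit

We encode weights as exponents of a variable $t$ in a Pfaffian. For Theorem 1 we read the weights one bit at a time. This doubles the exponents in each round. The main step replaces the matrix by one with small exponents whose Pfaffian has the same low-order terms, up to a scalar.

That step uses a local search on values of the variables, an idea from the unweighted algorithms of Geelen [G] and Geelen and Iwata [GI]. Passing to odd order and reading a blossom structure from a maximum spanning tree is inspired by [CGS].

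For Theorem 2 we run Harvey's recursion [H] on polynomial bases, so that the average degree only doubles when the dimension halves. This trade-off is familiar from polynomial matrix inversion and determinant computation [JV, LNZ].

## 2. Preliminaries

### Pfaffians

Identify alternating matrices with elements of the second exterior power, so that $a\wedge b=ab^T-ba^T$. Put
$$\exp M=\sum_S \operatorname{Pf}M[S]\;e_S,$$
where $e_S$ is the increasing wedge product of the unit vectors indexed by $S$. The Pfaffian sum formula gives, in every characteristic,
$$\exp(M+M')=\exp M\wedge\exp M',\qquad \exp(a\wedge b)=1+a\wedge b. \tag{1}$$
We also use $(\operatorname{Pf}M)^2=\det M$ and $\operatorname{Pf}(BMB^T)=\det B\,\operatorname{Pf}M$. For an alternating form $N$, we write $N[z_1,\dots,z_k]$ for the matrix $(N(z_i,z_j))$.

Pfaffians of matrices whose entries are polynomials in a constant number of variables can be computed in time polynomial in the order and the degree, for example by [MSV].

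For an alternating matrix $A$ of even order at least $2m$, define
$$X(x)=\sum_{j=1}^m x_j\,e_{2j-1}\wedge e_{2j},\qquad P_A(x)=\operatorname{Pf}(A+X(x)).$$
By (1), $P_A$ is multilinear. The coefficient of $x^I=\prod_{j\in I}x_j$ is the Pfaffian of $A$ with the index pairs $\{2j-1,2j\}$, $j\in I$, deleted.

### Reduction to finding a monomial

Intersection reduces to parity: take the direct sum and pair the two copies of each element.

Projection is removed as follows. Let $E$ be the alternating matrix with all entries above the diagonal equal to $1$. Index it by a copy of $V_p$, together with one extra index if $|V_c|$ is odd. Expansion along the first row shows that every principal Pfaffian of $E$ of even order equals $1$.

Replace $A$ by $A\oplus E$, and add the extra index, if any, to $V_c$. Pair each element of $V_p$ with its copy, at weight zero. If $F$ is a union of pairs, nonsingularity of $A[F\cup V_c\cup S]$ in the original instance forces $|S|\equiv|V_c|\pmod 2$. So the new instance is equivalent to the old one, and its order is even and $O(n)$.

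Number its pairs $\{2j-1,2j\}$ for $j\in[m]$. We may assume $m\ge1$. The solutions are exactly the complements of the sets $I$ for which $x^I$ occurs in $P_A$. **It therefore suffices to find a monomial of $P_A$ of minimum, or prescribed, weight.**

### Valuations

Let $K=\mathbb F(t)$. For $f\in K$, let $\operatorname{ord}f$ be its order at $t=0$, and put $|f|=2^{-\operatorname{ord}f}$. Then $|f+g|\le\max(|f|,|g|)$.

For a polynomial $P$ over $K$, let $\operatorname{ord}P$ be the minimum order of its coefficients. Translating the variables by elements of $\mathbb F$ preserves this order. We write $P\equiv Q\pmod{t^L}$ if $\operatorname{ord}(P-Q)\ge L$.

A matrix has *height at most $H$* if its entries are Laurent polynomials in $t$ with exponents in $[-H,H]$.

## 3. Compressing a Pfaffian

In this section we assume that a set $\Sigma\subseteq\mathbb F$ of $2(m+1)^2+1$ elements is available.

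**Proposition 3.** Let $A$ be alternating, of even order $n\ge2m$ and height at most $H$, with $\operatorname{Pf}A\ne0$. Let $H,L\ge1$. In $\operatorname{poly}(n,H,L)$ operations one can deterministically compute $\mu=\operatorname{ord}P_A$ and an alternating matrix $A'$, of order $4m$ and height at most $2mL$, such that
$$P_{A'}\equiv\gamma P_A\pmod{t^L}$$
for some $\gamma\in K$ with $\operatorname{ord}\gamma=-\mu$.

The point is that the height of $A'$ does not depend on $H$.

### 3.1 A bound from a tree

This subsection applies to any field with a non-archimedean absolute value.

Let $T$ be a tree on $J=\{0,\dots,m\}$ with a nonzero scalar $\tau_e$ on each edge. For $Y\subseteq J$, let $\lambda(Y)$ be the minimum of $|\tau_e|$ over the smallest subtree containing $Y$. For singletons put $\lambda=\infty$. We abbreviate $\lambda(\{i,j\})$ to $\lambda(ij)$, and similarly for larger sets. Note that
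$$\lambda(Y\cup Y')=\min(\lambda(Y),\lambda(Y'))\quad\text{if }Y\cap Y'\ne\emptyset. \tag{2}$$

Let $u_0,\dots,u_m,v_1,\dots,v_m$ be vectors. Let $N$ be an alternating form on a space containing all $v_j$ and all $u_i-u_j$. Orient $T$ arbitrarily, and for each edge $e=(i,j)$ put
$$y_e=\tau_e(u_i-u_j).$$
Give $y_e$ the *support* $\{i,j\}$, and give $v_j$ the support $\{j\}$. Let $Z$ be the indexed family consisting of $v_1,\dots,v_m$ and all $y_e$. Consider the condition
$$|N(z,z')|\le\lambda(\operatorname{supp}z\cup\operatorname{supp}z')\qquad\text{for all }z,z'\in Z. \tag{C}$$
For $S\subseteq[m]$, define
$$\Phi_S=\operatorname{Pf}N[(u_j-u_0,\ v_j)_{j\in S}].$$

**Lemma 4.** If (C) holds, then $|\Phi_S|\le1$ for every $S\subseteq[m]$.

*Proof.* We first extend (C) to non-tree pairs. For distinct $i,j$, let $\tau_{ij}$ be a scalar of least absolute value on the tree path from $i$ to $j$. Put $y_{ij}=\tau_{ij}(u_i-u_j)$, with support $\{i,j\}$. Then
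$$y_{ij}=\sum_e\pm(\tau_{ij}/\tau_e)\,y_e,$$
summed over that path. For each edge $e$ of the path and each $Y\subseteq J$,
$$\frac{\lambda(ij)}{\lambda(e)}\,\lambda(e\cup Y)\le\min\bigl(\lambda(ij),\lambda(e\cup Y)\bigr)\le\lambda(\{i,j\}\cup Y).$$
The first inequality holds because $\lambda(ij)$ and $\lambda(e\cup Y)$ are both at most $\lambda(e)$. The second follows from (2), since $\lambda(\{i,j\}\cup e)=\lambda(ij)$. Applying this in one argument of $N$ and then in the other extends (C) to all the vectors $y_{ij}$.

Let $T_S$ be a maximum spanning tree of the complete graph on $S\cup\{0\}$, with edge values $\lambda(ij)$. The differences $u_i-u_j$ along its edges arise from the vectors $u_j-u_0$, $j\in S$, by an integer transformation of determinant $\pm1$. Hence
$$|\Phi_S|=\frac{\bigl|\operatorname{Pf}N[(y_f)_{f\in T_S},(v_j)_{j\in S}]\bigr|}{\prod_{f\in T_S}\lambda(f)}.$$

A term of the Pfaffian in the numerator splits its $2|S|$ vectors into $|S|$ pairs. Give each pair the value $\lambda(\operatorname{supp}z\cup\operatorname{supp}z')$.

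Fix $\theta>0$. The relation $\lambda(ij)\ge\theta$ partitions $S\cup\{0\}$ into classes. A pair of value at least $\theta$ has both supports in one class $C$. At most $|C|+(|C|-1)$ of the vectors are supported in $C$, so at most $|C|-1$ pairs are. Thus at most $\sum_C(|C|-1)$ pairs have value at least $\theta$. By Kruskal's algorithm, exactly that many edges of $T_S$ have value at least $\theta$.

This holds for every $\theta$. So the sorted pair values are termwise at most the sorted edge values of $T_S$. Every term of the numerator is therefore bounded in absolute value by the denominator. ∎

### 3.2 Identities in odd order

Consider an alternating matrix of odd order,
$$M(x)=M_0+\sum_{j\in J}x_j\,a_j\wedge b_j,$$
with $M_0,a_j,b_j$ over $K$. For odd $k$, let $\psi(z_1,\dots,z_k)$ be the top-degree coefficient of
$$z_1\wedge\dots\wedge z_k\wedge\exp M(x).$$
Up to a fixed sign, this is the Pfaffian of $M(x)$ bordered by $z_1,\dots,z_k$.

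Write $\ell_j$ for the argument pair $(a_j,b_j)$. Put $\partial_j=\partial/\partial x_j$ and $\partial_S=\prod_{j\in S}\partial_j$. For arguments independent of $x$, equation (1) gives
$$\partial_j\psi(\cdots)=\psi(\cdots,\ell_j).$$
Define the polynomials
$$p_j=\psi(a_j),\qquad q_j=\psi(b_j),\qquad h_{jk}=q_j\,\partial_kp_j-p_j\,\partial_kq_j\quad(j\ne k).$$

Assume that every $p_j$ is nonzero. The rest of this subsection holds over $K(x)$, and also at any point where no $p_j$ vanishes.

Since $\psi$ is nonzero on vectors, $M$ has corank one. Write $M=\sum_i f_{2i-1}\wedge f_{2i}$, where the $f_i$ form a basis of the column space $U$ of $M$. By (1), $\exp M=\prod_i(1+f_{2i-1}\wedge f_{2i})$. Hence $\psi$ vanishes when all its arguments lie in $U$, and $U=\{z:\psi(z)=0\}$.

It follows that
$$N(z,z')=\psi(u,z,z')\qquad(z,z'\in U)$$
does not depend on the choice of $u$ with $\psi(u)=1$. We also have the standard Wick identity
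$$\psi(u,z_1,\dots,z_{2k})=\operatorname{Pf}N[z_1,\dots,z_{2k}]\qquad(z_i\in U). \tag{3}$$
Indeed, both sides are alternating and multilinear in the $z_i$. On an increasing tuple of the $f_i$, both equal $1$ if the tuple is a union of pairs $\{f_{2i-1},f_{2i}\}$, and both equal $0$ otherwise.

Put
$$u_j=a_j/p_j,\qquad v_j=p_jb_j-q_ja_j,\qquad d_{jk}=\partial_kp_j/p_j.$$
Then $\psi(u_j)=1$, $v_j\in U$, and $u_j\wedge v_j=a_j\wedge b_j$. Subtracting $u_i$ from each $u_j$ in $\psi(u_i,(u_j,v_j)_{j\in S})$ and applying (3) gives
$$\partial_Sp_i/p_i=\operatorname{Pf}N[(u_j-u_i,\ v_j)_{j\in S}]. \tag{4}$$
In particular $d_{ik}=N(u_k-u_i,v_k)$. So $d_{kk}=0$, and
$$N(u_j-u_i,v_k)=d_{ik}-d_{jk}. \tag{5}$$

**Lemma 5.** We have $h_{jk}=N(v_j,v_k)=-h_{kj}$. Fix $i\ne j$, and write $\Delta_k=d_{ik}-d_{jk}$. For $k\notin\{i,j\}$,
$$\partial_ih_{jk}=(d_{ji}+d_{ki})h_{jk}+(d_{kj}-d_{ij})h_{ki}+h_{ji}\Delta_k. \tag{6}$$
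For all $k\ne l$,
$$h_{kl}\,N(u_k-u_l,u_i-u_j)=\partial_l\Delta_k+(d_{ik}-d_{lk})\Delta_l+(d_{jl}-d_{kl})\Delta_k. \tag{7}$$

*Proof.* For argument lists $\mathbf z,\mathbf z'$, the expression
$$\psi(b_j,\mathbf z)\psi(a_j,\mathbf z')-\psi(a_j,\mathbf z)\psi(b_j,\mathbf z')$$
depends on $a_j,b_j$ only through $a_j\wedge b_j$. Both $h_{jk}$ and $\partial_ih_{jk}$ are sums of such expressions. So, after differentiating, we may replace $(a_j,b_j)$ by $(u_j,v_j)$. This gives
$$h_{jk}=-\psi(v_j,\ell_k)=\psi(u_k,v_j,v_k)=N(v_j,v_k)$$
and
$$
\begin{aligned}
\partial_ih_{jk}
&=\psi(v_j,\ell_i)\psi(u_j,\ell_k)-\psi(u_j,\ell_i)\psi(v_j,\ell_k)-\psi(v_j,\ell_k,\ell_i)\\
&=-h_{ji}d_{jk}+d_{ji}h_{jk}+\operatorname{Pf}N[v_j,v_k,u_i-u_k,v_i].
\end{aligned}
$$
By (5), the last Pfaffian equals $h_{jk}d_{ki}-(d_{ij}-d_{kj})h_{ki}+h_{ji}d_{ik}$. This proves (6).

Next, expand (4) for $S=\{k,l\}$:
$$\frac{\partial_k\partial_lp_i}{p_i}=d_{ik}d_{il}-h_{kl}N(u_k-u_i,u_l-u_i)-(d_{il}-d_{kl})(d_{ik}-d_{lk}).$$
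Since $\partial_ld_{ik}=\partial_k\partial_lp_i/p_i-d_{ik}d_{il}$, we obtain
$$\partial_ld_{ik}=h_{kl}N(u_k-u_l,u_i-u_l)-(d_{il}-d_{kl})(d_{ik}-d_{lk}).$$
Subtracting the same identity with $j$ in place of $i$ gives (7). ∎

### 3.3 Local optimality implies the tree condition

Let $\mathcal G$ be the list of the $(m+1)^2$ polynomials $p_j$ and $h_{jk}$. Call $\xi\in\mathbb F^J$ *admissible* if every $p_j(\xi)$ is nonzero and the graph $\{jk:h_{jk}(\xi)\ne0\}$ on $J$ is connected. Call an admissible point *stable* if
$$|\partial_Sg(\xi)|\le|g(\xi)|\qquad\text{for all }g\in\mathcal G\text{ and all }S\subseteq J\text{ with }|S|\le2.$$

**Lemma 6.** Let $\xi$ be stable. Let $T$ be a maximum spanning tree for the edge values $|h_{jk}(\xi)|$, and put $\tau_e=t^{\operatorname{ord}h_e(\xi)}$. Then $N,u_j,v_j$, evaluated at $\xi$, satisfy (C).

*Proof.* All quantities are evaluated at $\xi$ after differentiation. Since $T$ is maximum, $|h_{jk}|\le\lambda(jk)$, with equality on tree edges. Stability gives
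$$|\partial_Sh_{jk}|\le\lambda(jk)\ \ (|S|\le2),\qquad |d_{jk}|\le1,\qquad|\partial_ld_{jk}|\le1. \tag{8}$$
There are three kinds of pairs to check.

*The pair $v_j,v_k$.* Here $|N(v_j,v_k)|=|h_{jk}|\le\lambda(jk)$.

*The pair $y_e,v_k$, where $e=(i,j)$.* By (5), we must show
$$\lambda(ij)\,|\Delta_k|\le\lambda(ijk). \tag{9}$$
If $\lambda(ijk)=\lambda(ij)$, this follows from $|\Delta_k|\le1$. Otherwise $k\notin\{i,j\}$, and (2) gives $\lambda(ik)=\lambda(jk)=\lambda(ijk)$. By (8), every term of (6) other than $h_{ji}\Delta_k$ has absolute value at most $\lambda(ijk)$. Hence so does $h_{ji}\Delta_k$. Since $|h_{ji}|=\lambda(ij)$, this proves (9).

*The pair $y_e,y_f$, where $e=(i,j)$ and $f=(k,l)$.* By (7) and (8),
$$|N(y_e,y_f)|\le\lambda(ij)\max\bigl(|\partial_l\Delta_k|,|\Delta_k|,|\Delta_l|\bigr)\le\lambda(ij). \tag{10}$$
By symmetry, also $|N(y_e,y_f)|\le\lambda(kl)$. Put $\rho=\lambda(ijkl)$. We are done unless $\rho<\min(\lambda(ij),\lambda(kl))$.

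In that case the four indices are distinct, and (2) gives
$$\lambda(ik)=\lambda(jk)=\lambda(ijk)=\lambda(ijl)=\rho.$$
By (9), both $\lambda(ij)|\Delta_k|$ and $\lambda(ij)|\Delta_l|$ are at most $\rho$. Differentiating the rational-function identity (6) gives
$$h_{ji}\,\partial_l\Delta_k=\partial_l\partial_ih_{jk}-\partial_l\bigl((d_{ji}+d_{ki})h_{jk}\bigr)-\partial_l\bigl((d_{kj}-d_{ij})h_{ki}\bigr)-\Delta_k\,\partial_lh_{ji}.$$
The first three terms on the right have absolute value at most $\rho$, by (8). The last has absolute value at most $\lambda(ij)|\Delta_k|\le\rho$. Thus $\lambda(ij)|\partial_l\Delta_k|\le\rho$, and (10) gives $|N(y_e,y_f)|\le\rho$. ∎

### 3.4 Finding a stable point

Let $A$ be as in Proposition 3. Add a coordinate $e_0$, placed first. Put $\alpha=\sum_{j=1}^m e_{2j-1}$ and $\beta=\sum_{j=1}^m e_{2j}$, and take
$$M(x)=A+X(x_1,\dots,x_m)+e_0\wedge A\alpha+x_0\,e_0\wedge A\beta.$$
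Thus $(a_0,b_0)=(e_0,A\beta)$, and $(a_j,b_j)=(e_{2j-1},e_{2j})$ for $j\ge1$. Note that
$$p_0=P_A.$$

**Lemma 7.** A stable point for this matrix can be found deterministically in $\operatorname{poly}(n,H)$ operations.

*Proof.* We first show that $0$ is admissible. When $x_1=\dots=x_m=0$, the kernel of $M$ is spanned by $e_0+\alpha+x_0\beta$. The functional $z\mapsto\psi(z)$ vanishes on the columns of $M$, and $\psi(e_0)=\operatorname{Pf}A$. Hence
$$\psi(z)=\operatorname{Pf}A\cdot(e_0+\alpha+x_0\beta)^Tz.$$
So for $j\ge1$ we have $p_j(0)=\operatorname{Pf}A\ne0$ and $h_{j0}(0)=-(\operatorname{Pf}A)^2\ne0$.

Start at $\xi=0$. Suppose stability fails for some $g_0\in\mathcal G$ and some set $S$. Choose two variables that include those indexed by $S$, and fix all other variables at their current values. Each $g\in\mathcal G$ restricts to a polynomial $g^*$ of degree at most two in each free variable.

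For every nonzero $g^*$, take the coefficient of $t^{\operatorname{ord}g^*}$. The product of these coefficients is a nonzero bivariate polynomial over $\mathbb F$, of degree less than $|\Sigma|$ in each variable. Find a point of $\Sigma^2$ where it does not vanish, and use that point for the two free coordinates of $\xi$.

At the new point, each $g$ has absolute value $2^{-\operatorname{ord}g^*}$. This is at least the old value of $\max(|g(\xi)|,|\partial_Sg(\xi)|)$. So no $|g(\xi)|$ decreases, and $|g_0(\xi)|$ increases. In particular, the point stays admissible.

Each $g(\xi)$ has height $O(nH)$, so $|g(\xi)|$ has $O(nH)$ possible values. There are therefore $O(m^2nH)$ steps. Each step, including the stability test, needs polynomially many bordered Pfaffians in $t$ and at most two other variables. ∎

### 3.5 Proof of Proposition 3

Find a stable point $\xi$, and take $T,\tau,N,u_j,v_j$ as in Lemma 6. From now on, omit the coordinate $\xi_0$, on which $P_A$ does not depend. By multilinearity and (4),
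$$\frac{P_A(\xi+\delta)}{P_A(\xi)}=\sum_{S\subseteq[m]}\Phi_S\,\delta^S. \tag{11}$$
Lemmas 4 and 6 give $|\Phi_S|\le1$ for all $S$, and $\Phi_\emptyset=1$. Hence $\mu=\operatorname{ord}P_A(\xi)$, which we can compute.

**A parametrization.** Let $\theta_1<\dots<\theta_s$, where $s\le m$, be the distinct orders of the $\tau_e$. Define the level $r(e)$ by $\tau_e=t^{\theta_{r(e)}}$. For distinct members $z,z'$ of $Z$, let $r(z,z')$ be the largest level in the smallest subtree containing their supports.

Take indeterminates $\varepsilon_1,\dots,\varepsilon_s$ and a generic alternating matrix $(c_{zz'})$ indexed by $Z$. On the vector space over $\mathbb F(c,\varepsilon)$ with formal basis $Z$, define
$$\widehat N(z,z')=c_{zz'}\,\varepsilon_1\cdots\varepsilon_{r(z,z')},\qquad \widehat\tau_e=\varepsilon_1\cdots\varepsilon_{r(e)}.$$
Define vectors $\widehat u_j$ by $\widehat u_0=0$ and $\widehat u_i-\widehat u_j=y_e/\widehat\tau_e$ for each tree edge $e=(i,j)$. Put
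$$G(c,\varepsilon)=\widehat N[\widehat u_1,v_1,\dots,\widehat u_m,v_m].$$
Let $\Phi_S(c,\varepsilon)$ be the principal Pfaffian of $G(c,\varepsilon)$ on the pairs indexed by $S$. It is a polynomial in $c$ and a Laurent polynomial in $\varepsilon$. We claim that
$$\Phi_S(c,\varepsilon)\in\mathbb F[c,\varepsilon_2,\dots,\varepsilon_s]. \tag{12}$$

The entries of $G$ of types $uu$, $uv$ and $vv$ are homogeneous in $\varepsilon_1$, of degrees $-1$, $0$ and $1$ respectively. Each Pfaffian term has equally many factors of types $uu$ and $vv$. So $\varepsilon_1$ cancels.

For $r\ge2$, give $\mathbb F(c,\varepsilon)$ the $\varepsilon_r$-adic absolute value. Then $|\varepsilon_1\cdots\varepsilon_i|$ is nonincreasing in $i$, so $\widehat N$ and $\widehat\tau$ satisfy (C). By Lemma 4, no negative power of $\varepsilon_r$ occurs in $\Phi_S(c,\varepsilon)$. This proves (12).

**Rounding.** By bilinearity, the actual values $\Phi_S$ are obtained by substituting
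$$\varepsilon_1=t^{\theta_1},\qquad\varepsilon_r=t^{\theta_r-\theta_{r-1}}\ \ (r\ge2),\qquad c_{zz'}=t^{-\theta_{r(z,z')}}N(z,z').$$
By (C), each of these $c_{zz'}$ has nonnegative order. Let $c'_{zz'}$ be its power series truncated modulo $t^L$. Put
$$\varepsilon'_1=1,\qquad\varepsilon'_r=t^{\min(\theta_r-\theta_{r-1},\,L)}\ \ (r\ge2).$$
Every variable in (12) has changed by a multiple of $t^L$, and all their values have nonnegative order. Therefore
$$\Phi_S(c',\varepsilon')\equiv\Phi_S\pmod{t^L}. \tag{13}$$
The new values of $\widehat\tau_e$ have exponents in $[0,(m-1)L]$, and the new values of $\widehat N(z,z')$ have exponents in $[0,mL]$. So $G'=G(c',\varepsilon')$ has height at most $2mL$. It can be computed in polynomial time.

**Output.** With blocks of order $2m$, let
$$A'=\begin{pmatrix}-X(\xi)&I\\-I&-G'\end{pmatrix}.$$
The Schur complement formula gives
$$P_{A'}(\xi+\delta)=\operatorname{Pf}X(\delta)\cdot\operatorname{Pf}\bigl(X(\delta)^{-1}-G'\bigr)=(-1)^m\sum_S\Phi_S(c',\varepsilon')\,\delta^S.$$
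By (11) and (13), the proposition holds with $\gamma=(-1)^m/P_A(\xi)$. ∎

## 4. Proof of Theorem 1

By Section 2, we have a matrix $A$ over $\mathbb F$ with $P_A=\sum_Ic_Ix^I$. We must minimize $w(I)$ subject to $c_I\ne0$.

Suppose first that $\mathbb F$ is finite and $w$ is integral. If $\mathbb F$ is too small for Section 3, pass to an extension of size $m^{O(1)}$, found by exhaustive search.

**Ensuring nonsingularity.** For an alternating matrix $B$ of even order $n$ and height at most $H$, put
$$\widetilde B=B+t^{3m+nH}\sum_{j=1}^{n/2}e_{2j-1}\wedge e_{2j}.$$
The highest coefficient of $\operatorname{Pf}\widetilde B$ is $1$, so Proposition 3 applies to $\widetilde B$. Every Pfaffian term that uses an added entry has order at least $3m$. Hence
$$P_{\widetilde B}\equiv P_B\pmod{t^{3m}}. \tag{14}$$

**The invariant.** Let $b$ be least with $2^b>\max_j|w_j|$ and $b\ge0$. For $0\le s\le b$, let $w^{(s)}$ be $w/2^{b-s}$ rounded coordinatewise toward zero. Define
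$$R_s=\sum_Ic_I\,t^{w^{(s)}(I)}x^I,\qquad\mu_s=\operatorname{ord}R_s.$$
Then $R_0=P_A$, and $\mu_b$ is the optimum value.

We use Proposition 3 with $L=2m$. At stage $s$ we know $\mu_s$ and a matrix $A_s$, of order $4m$ and height at most $4m^2$, such that
$$P_{A_s}\equiv\gamma_sR_s\pmod{t^{2m}}\quad\text{for some }\gamma_s\in K\text{ with }\operatorname{ord}\gamma_s=-\mu_s. \tag{15}$$
The scalar $\gamma_s$ is never computed.

**Initialization.** Apply Proposition 3 to $\widetilde A$. By (14), the order returned is $0$ if $P_A\ne0$, and at least $3m$ otherwise. In the second case, report infeasibility. In the first, the output satisfies (15) for $s=0$.

**One scaling step.** Write $w^{(s+1)}=2w^{(s)}+\sigma$, where $\sigma\in\{-1,0,1\}^m$. Obtain $B$ from $A_s$ by substituting $t^2$ for $t$, and then multiplying row and column $2j-1$ by $t^{-\sigma_j}$ for each $j\in[m]$.

The substitution raises the precision in (15) to $4m$. The scaling multiplies the coefficient of $x^I$ by $t^{\sigma(I)-\sigma([m])}$, whose exponent lies in $[-m,m]$. With $\gamma'=t^{-\sigma([m])}\gamma_s(t^2)$, equations (14) and (15) therefore give
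$$P_{\widetilde B}\equiv\gamma'R_{s+1}\pmod{t^{3m}},\qquad\operatorname{ord}(\gamma'R_{s+1})\le m.$$

Apply Proposition 3 to $\widetilde B$, obtaining $\mu$ and $A_{s+1}$. Since $m<3m$, we have $\mu=\operatorname{ord}(\gamma'R_{s+1})\le m$. Thus
$$\mu_{s+1}=2\mu_s+\sigma([m])+\mu.$$
The scalar $\gamma$ in Proposition 3 has order $-\mu\ge-m$. Consequently
$$P_{A_{s+1}}\equiv\gamma P_{\widetilde B}\equiv\gamma\gamma'R_{s+1}\pmod{t^{2m}},$$
which is (15) for $s+1$.

Each step works with matrices of order $4m$ and height $O(m^3)$. So the optimum value is computed in $(b+1)\,n^{O(1)}$ operations.

**Recovering a solution.** Run the algorithm with weights $2^mw_j+2^{j-1}$. The optimal set for these weights is optimal for $w$. Its incidence vector is the binary expansion of the optimum value modulo $2^m$.

**Strong polynomiality.** Frank and Tardos [FT] give a strongly polynomial algorithm that replaces $w\in\mathbb Q^m$ by an integer vector $\bar w$ with $O(m^3)$-bit entries, such that
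$$\operatorname{sign}(\bar w\cdot z)=\operatorname{sign}(w\cdot z)\qquad\text{for all }z\in\{-1,0,1\}^m.$$
This preserves the optimal sets. After this preprocessing, $b=O(m^3)$.

**Rational matrices.** As in [IK], we reduce modulo primes. Clear denominators. Hadamard's inequality gives an integer $h$, polynomial in the encoding length of $A$, such that every $c_I$ has ordinary absolute value less than $2^h$. A nonzero $c_I$ is then nonzero modulo at least one of the first $h$ primes. A zero coefficient stays zero modulo every prime. So we solve the problem modulo each of these primes and return the best solution found. ∎

## 5. Proof of Theorem 2

We use two published results on polynomial matrices.

**Determinants [LNZ].** The determinant of a nonsingular $n\times n$ matrix over $\mathbb F[t]$ of degree at most $W$ can be computed in $\tilde O(Wn^\omega)$ operations. Singularity can be tested beforehand by a random evaluation.

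**Kernel bases [ZLS].** Let $P\in\mathbb F[t]^{k\times2k}$ have rank $k$, and let $Q\in\mathbb F[t]^{2k\times2k}$. Suppose that $s_j\ge0$ bounds the degree of column $j$ in both matrices, and that $\sum_js_j\le D$, where $D\ge k$. In $\tilde O(k^{\omega-1}D)$ operations one can compute a polynomial basis $B$ of the right kernel of $P$, together with the product $QB$, such that the column degrees of $QB$ sum to at most $D$.

The second statement combines three results of [ZLS]: the algorithm for an $s$-minimal kernel basis, the bound $\sum_js_j$ on the sum of its shifted column degrees, and the algorithm for products with unbalanced degrees.

### 5.1 Adaptive updates

**Lemma 8.** Let $M$ be a nonsingular $n\times n$ matrix. Let $U_i,V_i$, for $i\in[q]$, be given $n\times c$ matrices, where $q=O(n)$ and $c=O(1)$. Suppose all entries are polynomials of degree at most $W$. The following process can be carried out in $\tilde O(Wn^\omega)$ operations in total.

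For $i=1,\dots,q$, report $\det(M+U_iV_i^T)$. If it is nonzero, the caller may then choose to replace $M$ by $M+U_iV_i^T$.

*Proof.* By adding zero updates and an identity block, assume that $q$ is a power of two and $n=cq$. For an interval $I\subseteq[q]$, let $U_I$ and $V_I$ be the concatenations of the corresponding matrices. Define the $K$-vector space
$$\Gamma_I(M)=\{(y,z):y=V_I^TM^{-1}U_Iz\}.$$

We process intervals recursively. The call for $I$ receives a polynomial basis of $\Gamma_I(M)$, for the current $M$, whose column degrees sum to at most $D=2nW$. For the initial call, apply the kernel result with $P=(M\ \ {-U_{[q]}})$ and $Q=\operatorname{diag}(V_{[q]}^T,I_n)$.

If $I=\{i\}$, write the basis as $\binom YZ$. Then $Z$ is nonsingular, and
$$\det(M+U_iV_i^T)=\det M\cdot\frac{\det(Y+Z)}{\det Z}.$$
We maintain $\det M$, which has degree $O(nW)$. So this step costs $\tilde O(nW)$.

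Otherwise, split $I$ into halves $I_1,I_2$, and write elements of $\Gamma_I(M)$ as $(y_1,y_2,z_1,z_2)$. The subspace $z_2=0$ projects isomorphically onto $\Gamma_{I_1}(M)$. One application of the kernel result gives a basis of $\Gamma_{I_1}(M)$, and we recurse on $I_1$.

After that call, the matrix is $M'=M+U_{I_1}EV_{I_1}^T$, where the diagonal 0/1 matrix $E$ records the accepted updates. We claim that the subspace $z_1+Ey_1=0$ of $\Gamma_I(M)$ projects isomorphically onto $\Gamma_{I_2}(M')$.

To see this, put $v=M^{-1}U_Iz$. The constraint gives $M'v=U_{I_2}z_2$. Since $M'$ is nonsingular, $z_2$ determines $v$, and hence $y$ and $z_1$. Conversely, given $z_2$, put $v=M'^{-1}U_{I_2}z_2$ and $z_1=-EV_{I_1}^Tv$. Then $Mv=U_Iz$. This proves the claim.

Since $E$ is constant, the constraint does not increase column degrees. A second application of the kernel result gives a basis of $\Gamma_{I_2}(M')$, and we recurse on $I_2$.

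The bound $D$ is preserved throughout. There are $n/k$ calls of dimension $k$, and together they cost
$$\tilde O\bigl((n/k)\,k^{\omega-1}nW\bigr)=\tilde O(Wn^2k^{\omega-2}).$$
Summing over the $O(\log n)$ levels proves the lemma. ∎

### 5.2 Deleting variables

Let $M(x)=A+\sum_{e\in E}x_eB_e$, where $A$ and the $B_e$ are alternating matrices over $\mathbb F[t]$ of order $O(n)$ and degree $O(W)$. Negative exponents in the applications are removed by multiplying the matrix by $t^W$. This shifts all exponents of the Pfaffian equally.

Fix a target exponent $\nu$, and let $f=[t^\nu]\operatorname{Pf}M(x)$. Call $E'\subseteq E$ *good* if it contains the support of a monomial of $f$.

Choose independent uniform values $\xi_e$ from a sufficiently large extension field, and put
$$M_{E'}=A+\sum_{e\in E'}\xi_eB_e.$$
We test whether $E'$ is good by checking that $[t^\nu]\operatorname{Pf}M_{E'}\ne0$.

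With exact tests, each algorithm below examines a fixed sequence of polynomially many sets. By the Schwartz–Zippel lemma and a union bound, a field of polynomial size makes all these tests correct with high probability. Passing to such a field costs only polylogarithmic factors. In the same way, $\operatorname{Pf}M_E$ reveals which exponents occur in $\operatorname{Pf}M(x)$. This decides feasibility and gives the optimal $\nu$.

The test costs $\tilde O(nW)$ once $\det M_{E'}$ is known. In characteristic two, inspect the coefficient of $t^{2\nu}$. Otherwise, divide a nonzero determinant by its lowest term and take the power-series square root by Newton iteration. This gives the Pfaffian up to a nonzero constant and a known power of $t$.

A *pass* starts with a good set and $O(n)$ disjoint groups of its elements. It considers the groups in turn, and deletes a group whenever the remaining set is still good. Suppose that for each group the sum $\sum_e\xi_eB_e$ is given as $UV^T$, with $O(1)$ columns and degree $O(W)$. Then a pass costs $\tilde O(Wn^\omega)$ by Lemma 8. After a pass:

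> (∗) Every monomial of $f$ supported in the remaining set meets every surviving group.

Indeed, a group missed by such a monomial would have been deleted. In particular, once every remaining element has been tested as a singleton group, the remaining set is a minimal good set.

### 5.3 The four applications

**(a)** Use the matrix $A+\sum_jx_jt^{w_j}e_{2j-1}\wedge e_{2j}$, with $A$ from Section 2. One pass with singleton groups leaves the support of a monomial of the required weight. Its complement is the solution.

**(b)** For pairs $(a_e,b_e)$ in $\mathbb F^r$, equation (1) gives the classical formula
$$\operatorname{Pf}\sum_ex_et^{w_e}a_e\wedge b_e=\sum_{|I|=r/2}\det\bigl((a_e,b_e)_{e\in I}\bigr)\,t^{w(I)}x^I.$$
Split the pairs into $O(m/r)$ batches of size at most $r$. Run one pass with singleton groups for each batch. Forming the initial matrix, and updating it between passes, takes $O(1)$ polynomial matrix products per batch. The total cost is $\tilde O((m/r)\,Wr^\omega)$.

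**(c)** Use the Tutte matrix $\sum_{uv}x_{uv}t^{w(uv)}e_u\wedge e_v$. There may be $\Theta(n^2)$ variables, so we delete them in groups. The following procedure needs only that the support of each monomial has maximum degree at most two.

Assign each edge to one of its ends. Suppose each vertex has at most $d$ remaining assigned edges, where $d\ge4$ is a power of two. Split these edges into at most four groups of size at most $d/4$. The matrix of a group at $u$ has the form $e_u\wedge z$. So one pass over all groups costs $\tilde O(Wn^\omega)$.

By (∗), at most two groups survive at each vertex. We may therefore halve $d$. After $O(\log n)$ passes we have $d=4$, and one more pass leaves a minimal good set. This set is a perfect matching of the required weight.

**(d)** The matrix below is modelled on Gallai's vertex-doubling construction and on the linear representations of Mader's problem; see [S, W].

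Let $R$ be the set of terminals. We may assume $|R|\ge2k$. Choose field elements $\chi_s$, for $s\in R$, that are equal exactly for terminals in the same class. Also choose pairwise distinct field elements $\eta_s$.

Give each nonterminal $v$ two basis vectors $\alpha_v,\beta_v$. Give each terminal $s$ one basis vector $\alpha_s$, and put $\beta_s=\chi_s\alpha_s$. Add basis vectors $g_1,\dots,g_{|R|-2k}$. Define
$$M(x)=\sum_{uv\in E}x_{uv}t^{w(uv)}(\alpha_u\wedge\beta_v+\alpha_v\wedge\beta_u)+\sum_{v\notin R}\alpha_v\wedge\beta_v+\sum_{i=1}^{|R|-2k}g_i\wedge\sum_{s\in R}\eta_s^{\,i-1}\alpha_s.$$

Expand $\exp M(x)$ by (1), and regard a factor $\alpha_u\wedge\beta_v$ from the first sum as an arc from $u$ to $v$. A nonzero top-degree term has the following structure.

- Each nonterminal $v$ either uses its own factor $\alpha_v\wedge\beta_v$ and meets no arc, or has exactly one entering and one leaving arc.
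- All factors containing a $g_i$ are used. So exactly $2k$ terminals meet one arc each. The other terminals meet no arc and contribute a nonzero Vandermonde determinant.

The arcs therefore form $k$ vertex-disjoint paths between terminals, together with disjoint cycles on nonterminals. Cycles of length two are allowed. The monomial in $x$ determines these paths and cycles up to orientation.

The two orientations of a path with ends $s,s'$ together contribute its edge variables and powers of $t$, multiplied by
$$(\chi_{s'}-\chi_s)\;\alpha_s\wedge\alpha_{s'}\wedge\bigwedge_{v\text{ internal}}(\beta_v\wedge\alpha_v).$$
This is nonzero exactly when the path is an $\mathcal S$-path.

Thus every packing of $k$ $\mathcal S$-paths occurs as a monomial of $\operatorname{Pf}M(x)$, with its length as the exponent of $t$. Conversely, the support of every monomial has maximum degree at most two and contains such a packing. Since lengths are nonnegative, that packing has length at most the monomial's exponent of $t$.

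The least exponent $\nu$ is therefore the optimum length. For this $\nu$, every minimal good set is the edge set of an optimal packing.

Finally, the matrix of a group of edges assigned to $u$ has the form $\alpha_u\wedge z+z'\wedge\beta_u$. This is an explicit factorization with four columns and degree at most $W$. So the procedure in (c) finds a minimal good set in $\tilde O(Wn^\omega)$ operations. ∎
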